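\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\J}{\mathcal J}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\bn}{bn}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Brill--Noether existence in complete families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a compact subvariety of dimension $d$ in the moduli space $\M_g$ of smooth curves meets every Brill--Noether locus of expected codimension $d$, provided that $g\ge Cd^2$ with an absolute constant $C$. For arbitrary $d$ we prove that the virtual number of intersection points is non-negative.
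\end{abstract}

\section{Introduction}

By the theorem of Kempf \cite{kempf} and Kleiman--Laksov \cite{kl}, every smooth curve of genus $g$ carries a linear series of degree $n$ and dimension $r$ as soon as the number $\rho=g-(r+1)(g-n+r)$ is non-negative. For $\rho<0$ the curves that carry such a series form a closed subset $\B^r_n$ of the moduli space $\M_g$, of expected codimension $-\rho$. For $r=1$ these subsets make up the gonality filtration
\begin{equation}\label{gon}
\B^1_2\subset\B^1_3\subset\cdots\subset\B^1_{\lfloor (g+3)/2\rfloor}=\M_g .
\end{equation}
We always assume that $r\ge1$ and $g-n+r\ge2$, since the other loci with $\rho<0$ are empty. The existence problem for complete families asks whether the base of a family can supply the parameters that are missing in the Jacobian: {\it must a compact subvariety of $\M_g$ of dimension $-\rho$ intersect $\B^r_n$?}

The same question for Weierstrass loci is Arbarello's conjecture \cite{arb}, proved by Krichever \cite{kr}. For Brill--Noether loci the answer is known to be positive at the two ends of the range $1\le-\rho\le g-2$ allowed by Diaz' bound \cite{diaz}. For $\rho=-1$ the locus is a divisor whose class is a positive multiple of the Hodge class \cite{hm,eh}, and the hyperelliptic locus is itself a Weierstrass locus. For $\rho=-2$ and $r=1$ the class of the locus is computed in \cite{tar}, but we know of no general intersection theorem between the two ends. It follows from \cite{kr} that a compact $d$-fold contains a curve of gonality at most $g-d$. This improves on (\ref{gon}) only when $d$ exceeds about $g/2$, while the known constructions of compact subvarieties give dimensions of order $\log g$ (see \cite{har-mor}).

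Our main result solves the problem when the genus is large compared with the codimension, uniformly in $r$ and $n$: {\it there is an absolute constant $C$ such that, if $g\ge C\rho^2$, every compact subvariety of $\M_g$ of dimension $-\rho$ intersects $\B^r_n$} (Theorem \ref{main}). In particular, for $g\ge Cd^2$ a compact $d$-fold contains a curve of gonality at most $(g-d+3)/2$. We do not settle the problem for $-\rho>\sqrt{g/C}$. There we prove only the following weaker statement, which holds with no restriction on $\rho$: {\it the virtual class of $\B^r_n$ has non-negative degree on every compact subvariety of dimension $-\rho$} (Theorem \ref{nonneg}).

The Fulton--Lazarsfeld proof \cite{fl} of the classical theorem does not extend to families. It rests on the ampleness of a Picard bundle, and this fails in the directions of the base: already the normal bundle to the zero section of the family of Jacobians is dual to the Hodge bundle. The effectivity of $\B^r_n$ does not help either, since we have no way to move a compact subvariety into general position.

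In the next section we replace ampleness by the positivity of the form transverse to the foliation by periods of real normalized differentials of the third kind. This is the foliation used in \cite{gk} to reprove Diaz' theorem. Combined with the Hodge--Riemann relations, it gives the non-negativity. In Section 3 we express the virtual class through kappa classes, with characters of the symmetric group as coefficients. The existence theorem is deduced from this formula in Section 4.

\section{Real periods and the Brill--Noether class}

Throughout the paper $d=-\rho\ge1$, $n\ge0$, and
$$
a=r+1\ge2,\qquad b=g-n+r\ge2,\qquad ab=g+d .
$$
Let $\pi:\CC\to X$ be a family of smooth curves of genus $g\ge2$ with a section, over a smooth connected projective variety of dimension $d$. Every irreducible compact $d$-fold in $\M_g$ is the image of such an $X$ under a generically finite map: add a level structure, pass to a multisection, and resolve singularities.

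Let $\PP\to X$ be the relative Picard variety of degree $n$, and $\mathcal L$ a Poincar\'e bundle. The cohomology of $\mathcal L$ along the curves is computed, compatibly with base change, by a map of vector bundles $A\to B$ on $\PP$, with ${\rm rk}\,B-{\rm rk}\,A=b-a$. Put $c_i=c_i(B-A)$. Note that $\dim\PP=ab$.

\begin{dfn}
The virtual number of linear series in the family is
$$
\bn(X)=\int_\PP\det(c_{b+j-i})_{1\le i,j\le a}.
$$
\end{dfn}

By \cite[Theorem 14.4]{fulton}, this determinant is the class of a cycle supported on the set where the kernel of $A\to B$ has dimension at least $a$. Therefore {\it if $\bn(X)\neq0$, then the image of $X$ intersects $\B^r_n$.}

The relative symmetric power $S_n$ of $\CC$ is the zero scheme of the map $\OO(-1)\to B$ on the bundle of lines in $A$. It is smooth of the expected dimension $d+n$. Let $u:S_n\to\PP$ be the Abel map, $\D$ the universal divisor, and $x=c_1(\OO(1))$. Then
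\begin{equation}\label{push}
\OO(\D)=u^*\mathcal L\otimes\OO(1),\qquad u_*x^i=c_{b-a+1+i}\quad(i\ge0).
\end{equation}

For a divisor $D$ of degree zero on a curve $\Gamma$ there is a unique differential of the third kind with residue divisor $D/2\pi i$ and real periods. Its periods modulo $\mathbb Z$ identify the Jacobian with $H^1(\Gamma,\mathbb R/\mathbb Z)$. Thus the family of Jacobians $\J\to X$ is foliated by the loci where the periods are constant, and the intersection pairing defines a closed $2$-form on $\J$ transverse to the leaves. Its class $\theta$ is the rational class of the symmetric theta divisor trivialized along the zero section. We need two known properties of it.

\begin{lem}\label{theta}
The class $\theta$ is nef, and $\theta^g/g!$ is the class of the zero section of $\J$.
\end{lem}

For the second statement see \cite{dm,hain}. For the first, choose a class $H$ on $X$ such that $\theta+H$ is ample on $\J$. Its pullback under multiplication by $k$ is $k^2\theta+H$, so $\theta$ is a limit of ample classes.

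We also use the Hodge--Riemann relations for a product of nef classes. They follow from the Descent Lemma of Cattani, Kaplan and Schmid, applied once for each factor (see \cite{cks} and \cite[Section 3]{cattani}).

\begin{lem}\label{HR}
Let $\Y$ be a smooth projective variety, $H$ an ample class, and $Z$ a product of $\dim\Y-2m$ nef divisor classes. If $\alpha\in H^{m,m}(\Y,\mathbb R)$ and $\alpha HZ=0$, then $(-1)^m\int_\Y\alpha^2Z\ge0$, with equality only if $\alpha Z=0$.
\end{lem}

\begin{theo}\label{nonneg}
For every family as above, $\bn(X)\ge0$.
\end{theo}

\noindent{\bf Proof.}
Let $\Y$ and $\PP^a$ be the $a$-th fiber powers of $S_n$ and $\PP$ over $X$, and let $x_i$ be the class $x$ on the $i$-th factor of $\Y$. Let $\theta_i$ be the pullback of $\theta$ under the map $(D_1,\dots,D_a)\mapsto D_i-D_1$, and put
$$
Z=\prod_{i=2}^a\frac{\theta_i^{\,g}}{g!},\qquad \Pi=\prod_{i<j}(x_j-x_i),\qquad m=\binom a2 .
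$$
Then $\dim\Y-(a-1)g=2m$. By Lemma \ref{theta}, $Z$ is a product of nef classes, and it is the pullback of the class of the small diagonal $\delta:\PP\to\PP^a$. Hence (\ref{push}) gives, for $\beta\in H^*(\PP^a)$,
\begin{equation}\label{integral}
\int_\Y Z\,\beta\,x_1^{k_1}\cdots x_a^{k_a}=\int_\PP\delta^*\beta\,\prod_{i=1}^a c_{b-a+1+k_i}.
\end{equation}
Expanding the Vandermonde determinant $\Pi$, and then reversing the order of the rows, we obtain
\begin{equation}\label{square}
\int_\Y\Pi^2Z=a!\int_\PP\det(c_{b-a-1+i+j})=(-1)^m\,a!\,\bn(X).
\end{equation}

The class $x$ is ample relative to $u$, so $x+u^*\beta_0$ is ample on $S_n$ for some class $\beta_0$ on $\PP$. Let $H$ be the sum of its pullbacks to $\Y$. In view of (\ref{square}) and Lemma \ref{HR}, it remains to show that $\Pi HZ=0$.

We claim that $H^*(\Y)$ is generated over $H^*(\PP^a)$ by the $x_i$. On each fiber over $X$ this is Macdonald's theorem \cite{macdonald}. By Deligne's theorems \cite{deligne}, the resulting surjections of local systems on $X$ split, and the Leray spectral sequences of $\Y\to X$ and $\PP^a\to X$ degenerate. So the claim holds on the graded pieces of the Leray filtration, and therefore on $H^*(\Y)$.

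Thus any $\gamma\in H^{2m-2}(\Y)$ is a polynomial in the $x_i$ of degree less than $m$, with coefficients in $H^*(\PP^a)$. To compute $\int_\Y\Pi H\gamma Z$ by (\ref{integral}), we first apply $\delta^*$ to the coefficients, and then apply a linear functional that is symmetric in the $x_i$. After the first step $H$ becomes the symmetric polynomial $\sum_ix_i+a\beta_0$. Since $\Pi$ is alternating, we may replace $\gamma$ by its alternating part. That part is zero, because a non-zero alternating polynomial has degree at least $m$. By Poincar\'e duality, $\Pi HZ=0$. \hfill$\square$

\begin{rem}
For $r=1$ this is the Hodge index inequality for the class $x_2-x_1$ on the leaves of the foliation of $\Y$ by real periods. In general, the proof shows that $\bn(X)=0$ if and only if $\Pi Z=0$. We are able to exclude this only in the range $g\ge Cd^2$, by the computation that follows.
\end{rem}

\section{Kappa classes and characters}

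Let $K$ be the relative canonical class of $\pi$, let $\E$ be the Hodge bundle, and $\kappa_j=\pi_*K^{j+1}$. For a partition $\mu$ we write $\kappa_\mu=\prod_i\kappa_{\mu_i}$, and $|\Aut\mu|$ for the product of the factorials of the multiplicities of its parts. Classes of degree $d$ on $X$ are identified with numbers.

For a virtual bundle $G$ put $\Eu_v(G)=\sum_ic_i(G)\,v^{\,{\rm rk}\,G-i}$. Let $\beta_j=B_{j+1}/(j(j+1))$, where $B_j$ are the Bernoulli numbers. These are the coefficients of Stirling's series; they vanish for even $j$, and $|\beta_j|\le j^j$. Mumford's formula \cite{mum} reads
\begin{equation}\label{mumford}
\Eu_v(\E^*)=v^g\exp\Big(-\sum_{j\ge1}\beta_j\kappa_jv^{-j}\Big).
\end{equation}

Let $F=\pi_*\OO_\D(\D)$ on $S_n$. Its pullback to the fiber power $\CC^n$ has Chern roots $\ell_i=-K_i+\sum_{j<i}\Delta_{ij}$, where $\Delta_{ij}$ are the diagonals. The next lemma is a form of the exponential formula used in the study of tautological relations \cite{ionel,pp}.

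\begin{lem}\label{expo}
Let $f$ be a power series, and
$I=\sum_{n\ge0}\frac{t^n}{n!\,\hbar^n}\prod_{k=1}^nf(k\hbar)$.
Then $\hbar\log I$ is a power series in $t$ and $\hbar$, and
$$
\sum_{n\ge0}\frac{t^n}{n!}\,(\CC^n\to X)_*\prod_{i=1}^nf(\ell_i)=\exp\Big(\pi_*\big(\hbar\log I\,\big|_{\hbar=-K}\big)\Big).
$$
\end{lem}

\noindent{\bf Proof.}
Put $h_i=-K_i$, and regard $h_i$, $\Delta_{ij}$ as formal symbols subject only to the relations $\Delta_{ij}^2=h_i\Delta_{ij}=h_j\Delta_{ij}$ and $\Delta_{ij}\Delta_{jk}=\Delta_{ij}\Delta_{ik}$, which hold on $\CC^n$. These relations bring $\prod_i f(\ell_i)$ to the form $\sum_PG_P\Delta_P$. Here $P$ runs over the set partitions of $\{1,\dots,n\}$, $\Delta_P$ is the corresponding diagonal, and $G_P$ is a power series in one variable $h_J$ for each block $J$ of $P$.

For a set partition $Q$, substitute $h_J$ for $h_i$ and for $\Delta_{ij}$ when the indices lie in a block $J$ of $Q$, and substitute $0$ for the other $\Delta_{ij}$. This respects the relations, and gives
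$$
\prod_{J\in Q}\prod_{k=1}^{|J|}f(kh_J)=\sum_{P\ {\rm refines}\ Q}G_P\prod_{J'\in P}h_{J'}^{|J'|-1},
$$
where $h_{J'}=h_J$ for $J'\subset J$. These equations determine the $G_P$ recursively, starting with the finest partition. Write $\hbar\log I=\sum_k g_k(\hbar)\,t^k/k!$. The identity $I=\exp\log I$ says that $G_P=\prod_{J\in P}g_{|J|}(h_J)$ is a solution. Hence the $g_k$ are power series, and the pushforward of $\prod_i f(\ell_i)$ equals $\sum_P\prod_{J\in P}\pi_*g_{|J|}(-K)$. Summation over $n$ gives the lemma. \hfill$\square$

\medskip
We now define the universal polynomials that enter the answer. Let $p_1,p_2,\dots$ be variables, with $p_k$ of weight $k$. Put $U=\sum_{l\ge1}\hbar^{l/2}U_l$, where
\begin{equation}\label{U}
U_l=-\frac{p_{l+1}\,\eta^{l+2}}{(l+1)(l+2)}+\frac{p_l\,\eta^l}{2l}-\sum_{1\le m\le l/2}\beta_m\binom{l-m-1}{m-1}p_{l-m}\,\eta^{l-2m}.
\end{equation}
Let $\langle\,\cdot\,\rangle$ be the Gaussian average in $\eta$: odd powers go to $0$, and $\langle\eta^{2k}\rangle=(2k-1)!!\,p_1^{-k}$. Define $\psi_j$ and $\Phi_j$ by
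$$
\log\langle e^U\rangle=\sum_{j\ge1}\psi_j\hbar^j,\qquad \Phi_j=(-1)^{j+1}p_1^{3j}\psi_j .
$$
For a Laurent polynomial in the $p_k$, let $\|\cdot\|$ be the sum of the absolute values of its coefficients.

\begin{lem}\label{Phi}
Each $\Phi_j$ is a polynomial of weight $4j$, and $\|\Phi_j\|\le(C_0j)^j$ with an absolute constant $C_0$. The first of them is
\begin{equation}\label{Phi1}
\Phi_1=\tfrac1{24}\,(p_1^4-6p_1p_3+5p_2^2).
\end{equation}
\end{lem}

\noindent{\bf Proof.}
If $\eta$ is given weight $-1/2$, then $U_l$ has weight $l/2$, so $\psi_j$ has weight $j$. The coefficient of $\hbar^j$ in $e^U$ is the sum of the products $U_{l_1}\cdots U_{l_s}/s!$ over the compositions $l_1+\dots+l_s=2j$. There are fewer than $4^j$ compositions.

Consider a monomial of such a product in which the indices of the factors $\beta_m$ add up to $m_0$. Its degree in $\eta$ is at most $2(j+s-m_0)\le6j$. So its average has a pole of order at most $3j$ in $p_1$. Moreover, the double factorial and the factors $\beta_m$ together contribute at most $(6j)^{j+s-m_0}j^{m_0}\le(6j)^{j+s}$. The remaining numerical coefficients in (\ref{U}) have absolute values with sum at most $2^l$, and $(6j)^s/s!\le e^{6j}$. Thus the coefficient of $\hbar^j$ in $\langle e^U\rangle$ has norm at most $(96e^6j)^j$.

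Passing to the logarithm is a summation over the compositions of $j$. It preserves the bound on the pole, and multiplies the bound on the norm by at most $2^j$. Finally, $\psi_1=\langle U_2+U_1^2/2\rangle$, which gives (\ref{Phi1}). \hfill$\square$

\medskip
Let $v_1=0$, let $v_2,\dots,v_a$ be variables, and $R(y)=\prod_{i=1}^a(y+v_i)$. We shall apply Lemma \ref{expo} to $f(\ell)=\prod_{i\ge2}(v_i+\ell)^{-1}$, for which
$$
I=\sum_{m\ge0}I_m,\qquad I_m=\frac{t^m}{R(\hbar)R(2\hbar)\cdots R(m\hbar)} .
$$
Let $y=y(t)$ be the power series with $R(y)=t$ and $y(0)=0$. Put $w_i=y+v_i$, and specialize $p_k=\sum_{i=1}^aw_i^{-k}$. In particular $p_1=R'(y)/R(y)$.

\begin{lem}\label{wkb}
The coefficient of $\hbar^0$ in $\log I$ is $-\frac12\log\big(R'(y)/R'(0)\big)$. For $j\ge1$ the coefficient of $\hbar^j$ is $\psi_j+\beta_j\sum_{i\ge2}v_i^{-j}$.
\end{lem}

\noindent{\bf Proof.}
Put $\epsilon_i=1/v_i$ for $i\ge2$, and $s=t\epsilon_2\cdots\epsilon_a$. Then
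$$
I_m=\frac{(s/\hbar)^m}{m!}\prod_{i\ge2}\prod_{k=1}^m(1+k\hbar\epsilon_i)^{-1},\qquad y\prod_{i\ge2}(1+\epsilon_iy)=s .
$$
Both sides of the $j$-th asserted identity are $s^{-j}$ times a power series in the $s\epsilon_i$. So we may set $s=1$. Fix real numbers $0<\delta_i\le1$ and put $\epsilon_i=\hbar^2\delta_i$. We compute in two ways the asymptotic expansion of the convergent sum $I$ as $\hbar\to+0$.

First, $e^{-1/\hbar}I$ is the expectation of the double product above, when $m$ is a Poisson variable with mean $1/\hbar$. By Taylor's formula, discarding the terms of degree at least $q$ in $\epsilon$ changes this product by at most $(am^2\hbar^3)^q$. The expectation of this error is $O(\hbar^q)$. Hence the asymptotic expansion of $\log I$ is obtained from the formal series $\log I$ by the substitution $\epsilon_i=\hbar^2\delta_i$.

Second, we use Laplace's method. Now $y$ is the positive root of $R(y)=t$; both $y$ and $p_1$ tend to $1$. Let $\gamma(w)=\hbar^{w/\hbar}\,\Gamma(w/\hbar+1)$, so that $I_m=t^m\prod_i\gamma(v_i)/\gamma(v_i+m\hbar)$. Uniformly for $w\ge1/2$ we have Stirling's series
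$$
\log\gamma(w)\sim\frac{w\log w-w}{\hbar}+\frac12\log\frac{2\pi w}{\hbar}+\sum_{j\ge1}\beta_j\Big(\frac\hbar w\Big)^j .
$$
Write $m\hbar=y-\hbar^{1/2}\eta$. For $|\eta|\le\hbar^{-1/10}$, expansion in powers of $\hbar^{1/2}\eta$ gives
$$
I_m\sim e^{S/\hbar}\sqrt{\frac{\hbar R'(0)}{2\pi R(y)}}\;
\exp\Big(\sum_{j\ge1}\beta_j\hbar^j\sum_{i\ge2}v_i^{-j}\Big)\,e^{-p_1\eta^2/2+U},
$$
where $U$ is given by (\ref{U}) and $S=ay-\sum_{i\ge2}\epsilon_i^{-1}\log(1+\epsilon_iy)$. The ratio $I_m/I_{m-1}=t/R(m\hbar)$ decreases with $m$. So the terms with $|\eta|>\hbar^{-1/10}$ make a relative contribution smaller than any power of $\hbar$. To the same accuracy, Poisson summation gives
$$
\sum_m\eta^ke^{-p_1\eta^2/2}=\sqrt{\frac{2\pi}{\hbar p_1}}\;\langle\eta^k\rangle .
$$
Therefore
$$
\log I\sim\frac S\hbar-\frac12\log\frac{R'(y)}{R'(0)}+\sum_{j\ge1}\hbar^j\Big(\psi_j+\beta_j\sum_{i\ge2}v_i^{-j}\Big).
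$$
All the coefficients here are analytic in $\epsilon$ at $\epsilon=0$, and may be replaced by their Taylor series.

The two expansions must agree. In each of them the coefficient of a given power of $\hbar$ is a polynomial in the $\delta_i$. Comparing the coefficients of these polynomials proves the lemma. \hfill$\square$

\medskip
From now on we regard the $p_k$ as power sums in the ring of symmetric functions, with its usual scalar product $(\ ,\ )$. Let $\lambda$ be the rectangular partition with $a$ rows of length $b$, and $s_\lambda$ its Schur function. Write $\Phi_\mu=\prod_i\Phi_{\mu_i}$.

\begin{theo}\label{formula}
If $3d\le g$, then
\begin{equation}\label{char}
\bn(X)=\sum_{\mu\vdash d}\frac{\kappa_\mu}{|\Aut\mu|}\,\big(s_\lambda\,,\,p_1^{\,g-3d}\,\Phi_\mu\big).
\end{equation}
\end{theo}

\noindent{\bf Proof.}
Put $\Omega=\sum_{\mu\vdash d}\kappa_\mu\Phi_\mu/|\Aut\mu|$. Combine Lemmas \ref{expo} and \ref{wkb}, using $\pi_*1=0$, $\pi_*(-K)=2-2g$ and $\pi_*(-K)^{j+1}=(-1)^{j+1}\kappa_j$. The terms with $\beta_j$ cancel against (\ref{mumford}), and we get
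\begin{equation}\label{series}
\begin{split}
\sum_{m\ge0}t^m\int_{S_m}\prod_{i\ge2}\Eu_{v_i}(\E^*-\OO-F)
&=R'(y)^{g-1}\int_X\exp\sum_{j\ge1}(-1)^{j+1}\psi_j\kappa_j\\
&=R'(y)^{g-1}p_1^{-3d}\,\Omega .
\end{split}
\end{equation}

For a Laurent polynomial $\Psi(w_1,\dots,w_a)$, let $\Res\Psi$ be the coefficient of $(w_1\cdots w_a)^{-1}$, and put
$$
\Psi^\flat(v_2,\dots,v_a)=\Res_{y=0}\Psi(y,y+v_2,\dots,y+v_a)\,dy .
$$
Then $\Res\Psi$ is the coefficient of $(v_2\cdots v_a)^{-1}$ in $\Psi^\flat$, as one checks on monomials. The polynomial $V=\prod_{i\neq j}(w_i-w_j)$ is invariant under simultaneous translations. Hence $\Res(V\Psi)$ depends only on $\Psi^\flat$.

We apply this to
$$
\Psi_1=\int_\PP\prod_{i=1}^a\Eu_{w_i}(B-A),\qquad
\Psi_2=(w_1\cdots w_a)^{b-a}\,p_1^{\,g-3d}\,\Omega ,
$$
where $p_k=\sum_i w_i^{-k}$. The second is a Laurent polynomial because $3d\le g$. By (\ref{push}), we have $u^*(B-A)\otimes\OO(1)=\E^*-\OO-F$ in $K$-theory, and $\Res_{y=0}\Eu_y(B-A)\,y^i\,dy=u_*x^i$. So $\Psi_1^\flat$ is the coefficient of $t^n$ in (\ref{series}). The substitution $t=R(y)$ shows that this coefficient equals
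$$
\Res_{y=0}\frac{R'(y)^g}{R(y)^{n+1}}\;p_1^{-3d}\,\Omega\,dy=\Psi_2^\flat ,
$$
since $g-n-1=b-a$. Thus $\Res(V\Psi_1)=\Res(V\Psi_2)$.

Expanding $V$ as in (\ref{square}) gives $\Res(V\Psi_1)=a!\,\bn(X)$. On the other hand, in the variables $z_i=1/w_i$ the number $\Res(V\Psi_2)$ is the constant term of
$$
\prod_{i\neq j}(1-z_i/z_j)\cdot(z_1\cdots z_a)^{-b}\,p_1^{\,g-3d}\,\Omega .
$$
Since $s_\lambda(z_1,\dots,z_a)=(z_1\cdots z_a)^b$, Weyl's integration formula identifies this constant term with $a!\,(s_\lambda,p_1^{\,g-3d}\Omega)$. \hfill$\square$

\begin{rem}
The cancellation of Stirling's series against Mumford's formula is the one familiar from Givental's work on the equivariant Gromov--Witten theory of projective spaces \cite{givental}.
\end{rem}

\section{Proof of the existence theorem}

Put $N=ab=g+d$. Let $\mathcal V$ be the irreducible unitary representation of shape $\lambda$ of the symmetric group on $N$ letters, $f^\lambda$ its dimension, and $\tau={\rm tr}/f^\lambda$ the normalized trace on ${\rm End}\,\mathcal V$.

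Given a polynomial $\Phi$ of weight $k$ and a set $J$ of $k$ letters, define an operator $\Phi^J$ on $\mathcal V$ by replacing each monomial $p_\sigma$ with the average of the permutations of $J$ of cycle type $\sigma$. Its operator norm is at most $\|\Phi\|$. By the Frobenius formula, for disjoint sets $J_i$ of sizes $4\mu_i$,
\begin{equation}\label{frob}
\big(s_\lambda\,,\,p_1^{\,g-3d}\,\Phi_\mu\big)=f^\lambda\,\tau\Big(\prod_i\Phi_{\mu_i}^{J_i}\Big).
\end{equation}
We begin with the case $d=1$, which supplies the two numbers on which the general argument depends.

\medskip
\noindent{\bf The case of divisors.}
Let $Y=24\,\Phi_1^J$, where $|J|=4$. This operator is self-adjoint, and it is scalar on each isotypic component of $\mathcal V$ under the permutations of $J$. By (\ref{Phi1}), its value is $0$ for the shapes $(4)$ and $(1^4)$, it is $-2/3$ for $(3,1)$ and $(2,1,1)$, and it is $9$ for $(2,2)$.

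The component of shape $\sigma$ has relative dimension
$$
\frac{f^\sigma f^{\lambda/\sigma}}{f^\lambda}=\frac{(f^\sigma)^2}{24}\cdot\frac{\prod_{c}(a+c)(b-c)}{N(N-1)(N-2)(N-3)},
$$
where $c$ runs over the contents of the four boxes of $\sigma$. This is the hook length formula for the complement of $\sigma$ in the rectangle (see \cite{stanley}). It follows that
\begin{equation}\label{mean}
\tau(Y)=\frac{(a^2-1)(b^2-1)(N+2)}{(N-1)(N-2)(N-3)}\ \ge\ \frac34 .
\end{equation}
The inequality holds because $(a^2-1)(b^2-1)\ge\frac34(N^2-4)$ for $a,b\ge2$.

For $d=1$ and $g\ge3$, Theorem \ref{formula} now gives $\bn(X)=f^\lambda\tau(Y)\kappa_1/24$. For $a=2$ and $b=k$ this is $\frac{6(k+1)(2k-4)!}{k!\,(k-2)!}$ times the Hodge class $\kappa_1/12$, in agreement with \cite{hm}. Note that the eigenvalues of $Y$ and formula (\ref{mean}) were found for every $d$. What matters below is that the mean value, at least $3/4$, exceeds the absolute value $2/3$ of the negative eigenvalue.

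\medskip
For $d>1$ the terms of (\ref{char}) have different signs, and we shall show that the term with $\kappa_1^d$ dominates the rest. We first compare the kappa monomials.

\begin{lem}\label{KT}
For every partition $\mu$ of $d$,
$$
0\le\kappa_\mu\le\kappa_1^d\,\prod_i(2g-2)^{1-\mu_i}.
$$
\end{lem}

\noindent{\bf Proof.}
The class $K$ is nef \cite{arakelov}, and each $\kappa_\mu$ is a product of the classes $K_i$ on a fiber power of $\CC$. This gives the first inequality.

Let $j\ge2$, and let $\alpha$ be a kappa monomial of degree $d-j$. Write $\alpha$ as such a product, add two more factors $\CC$, and consider the numbers
$$
s_i=\int K_1^iK_2^{\,j+2-i}\,\alpha=\kappa_{i-1}\kappa_{j+1-i}\,\alpha,\qquad 1\le i\le j+1 .
$$
Add to all the nef classes a small multiple of an ample class symmetric in the two new factors. The perturbed sequence is positive and symmetric. It is log-concave by the Khovanskii--Teissier inequalities \cite[Section 1.6]{laz}, so it is smallest at its ends. In the limit we get $s_1\le s_2$, that is, $(2g-2)\kappa_j\alpha\le\kappa_1\kappa_{j-1}\alpha$. Iteration gives the lemma. \hfill$\square$

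\medskip
Next we compare their coefficients. Put $L=\lfloor N/4\rfloor-d$, and assume that $L\ge(250d)^2$. Choose $L$ disjoint sets of four letters; at least $4d$ letters remain free. The corresponding operators $Y_1,\dots,Y_L$ commute. We regard them as functions on a common orthonormal eigenbasis, so that $\tau$ is the mean value. Let
$$
\bar Y=\frac1L\sum_iY_i,\qquad M=\max\Big(\bar Y,\frac23\Big),\qquad
T_m=\binom Lm^{-1}e_m(Y_1,\dots,Y_L),
$$
where $e_m$ is the elementary symmetric polynomial. Since $\bar Y\ge-2/3$, we have $|\bar Y|\le M$. The following estimate compares sampling with and without replacement, as in the finite form of de Finetti's theorem \cite{df}.

\begin{lem}\label{sample}
We have $\tau(T_d)\ge\frac1{22}\,\tau(M^d)$, and $\tau(|T_m|)\le2\,(3/2)^{d-m}\,\tau(M^d)$ for $0\le m\le d$.
\end{lem}

\noindent{\bf Proof.}
Put $y_i=Y_i-\bar Y$. Then $\sum_i y_i=0$ and $|y_i|\le10$. For complex $\zeta$,
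$$
\Big|\prod_i(1+\zeta y_i)\Big|^2\le\exp\sum_i\big(2y_i\,{\rm Re}\,\zeta+y_i^2|\zeta|^2\big)\le\exp(100L|\zeta|^2).
$$
Cauchy's estimate on the circle $|\zeta|^2=k/(100L)$ gives $|e_k(y)|\le(100eL)^{k/2}$ for $k\ge1$. We also have $e_1(y)=0$, and
$$
T_m=\sum_{k=0}^m\binom mk\binom Lk^{-1}e_k(y)\,\bar Y^{m-k},\qquad \binom mk\binom Lk^{-1}\le\Big(\frac mL\Big)^k .
$$
Since $M\ge2/3$ and $15\sqrt e<25$, it follows that
\begin{equation}\label{approx}
|T_m-\bar Y^m|\le M^m\sum_{k\ge2}\Big(\frac{25d}{\sqrt L}\Big)^k\le\frac{M^m}{90}.
\end{equation}
Hence $|T_m|\le2M^m\le2(3/2)^{d-m}M^d$, which is the second assertion.

Let $A_0=\tau\big(\max(\bar Y,0)^d\big)$. By (\ref{mean}) and convexity, $A_0\ge(3/4)^d$, so $(2/3)^d\le\frac89A_0$. Therefore
$$
\tau(\bar Y^d)\ge A_0-(2/3)^d\ge\tfrac19A_0,\qquad \tau(M^d)\le A_0+(2/3)^d\le\tfrac{17}9A_0 .
$$
Together with (\ref{approx}) this gives $\tau(T_d)\ge(\frac1{17}-\frac1{90})\,\tau(M^d)\ge\frac1{22}\,\tau(M^d)$. \hfill$\square$

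\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $r\ge1$ and $g-n+r\ge2$, and suppose that $d=(r+1)(g-n+r)-g$ satisfies $d\ge1$ and $g\ge Cd^2$. Then every compact subvariety of $\M_g$ of dimension at least $d$ contains a curve carrying a linear series of degree $n$ and dimension $r$.
\end{theo}

\noindent{\bf Proof.}
Cutting by hyperplanes, we may assume that the subvariety is irreducible of dimension $d$. Choose a family over $X$ as in Section 2, with $X$ generically finite over it. The class $\kappa_1$ is ample on $\M_g$ \cite{mum-stab}, so $\kappa_1^d>0$ on $X$. For $C$ large we have $n\ge0$, $3d\le g$ and $L\ge(250d)^2$. We show that $\bn(X)>0$.

Split each partition $\mu$ of $d$ into $m$ parts equal to $1$ and a partition $\nu$ of $d-m$ with all parts at least $2$. In (\ref{frob}), place the factors $\Phi_{\nu_i}$ on the free letters, and call their product $\widehat\Phi_\nu$. The $m$ factors $\Phi_1$ may be placed on any $m$ of the $L$ chosen sets. Averaging over these placements, we get from Theorem \ref{formula}
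\begin{equation}\label{sum}
\frac{\bn(X)}{f^\lambda}=\sum_{m,\,\nu}\frac{\kappa_1^m\kappa_\nu}{24^m\,m!\,|\Aut\nu|}\;\tau\big(T_m\widehat\Phi_\nu\big).
\end{equation}

Let $Q=\kappa_1^d\,\tau(M^d)/(24^d\,d!)$, which is positive. By Lemma \ref{sample}, the term of (\ref{sum}) with $m=d$ is at least $Q/22$. For the other terms we use
$$
|\tau(T_m\widehat\Phi_\nu)|\le\tau(|T_m|)\prod_i\|\Phi_{\nu_i}\|,\qquad \frac{d!}{m!}\le d^{\,d-m}.
$$
By Lemmas \ref{Phi}, \ref{KT} and \ref{sample}, the term indexed by $\nu$ has absolute value at most
$$
\frac{2Q}{|\Aut\nu|}\prod_i\omega_{\nu_i},\qquad{\rm where}\quad \omega_j=\frac{(36\,C_0\,d\,j)^j}{(2g-2)^{j-1}} .
$$
Summing over $\nu$, we obtain
\begin{equation}\label{final}
\frac{\bn(X)}{f^\lambda Q}\ \ge\ \frac1{22}-2\Big(\exp\Big(\sum_{j=2}^d\omega_j\Big)-1\Big).
\end{equation}

Put $\varepsilon=36C_0d^2/(2g-2)$, so that $\varepsilon\le36C_0/C$. For $2\le j\le d$ we have $j^j\le j^2d^{\,j-2}$, and hence $\omega_j\le36C_0\,j^2\varepsilon^{j-1}$. Thus $\sum_j\omega_j$ tends to zero as $C\to\infty$, uniformly in $g$, $r$ and $n$. For $C$ large enough the right-hand side of (\ref{final}) is positive. Then $\bn(X)>0$, and the subvariety intersects $\B^r_n$. \hfill$\square$

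\begin{cor}
If $g\ge Cd^2$, every compact subvariety of $\M_g$ of dimension at least $d$ contains a curve of gonality at most $\lfloor(g-d+3)/2\rfloor$.
\end{cor}

Indeed, for $r=1$ and $n=\lfloor(g-d+3)/2\rfloor$ the number $-\rho$ equals $d$ or $d-1$. So Theorem \ref{main} applies, unless $\rho\ge0$, in which case the classical existence theorem does.

\end{document}
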